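# Editing to Map Graphs on Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A map graph records which regions of a map touch, where contact at a single point counts. Map graphs on a surface generalize the graphs embeddable in it, but they contain arbitrarily large cliques and are closed neither under minors nor under edge deletion. We give an algorithm that decides, in time $f(g,k)\cdot n^4$, whether at most $k$ vertex deletions, edge deletions and edge insertions turn an $n$-vertex graph into a map graph of Euler genus at most $g$. It also outputs the operations and the map.

To our knowledge, no polynomial-time recognition algorithm was known on any surface other than the sphere. No fixed-parameter algorithm was known for any of the three modification problems, even on the sphere. The proof combines the few cliques tree decomposition of Fomin, Lokshtanov, Panolan, Saurabh and Zehavi with a lemma that glues together two unrelated maps of the same annulus.

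## 1 Introduction

This paper studies how far a given graph is from being a map graph on a given surface. Chen, Grigni and Papadimitriou [4] introduced map graphs as a model of topological inference. The vertices are countries, and two countries are adjacent if they share at least one point.

Formally, a *witness* of a graph $G$ is a bipartite graph $B$ between $V(G)$ and a set of *special vertices*, such that two vertices are adjacent in $G$ exactly when they have a common neighbor in $B$. It is a *$(g,d)$-witness* if it has Euler genus at most $g$ and every special vertex has degree at most $d$. Here $2\le d\le\infty$. A graph with such a witness is a *$(g,d)$-map graph*. For $d\geq 3$ these are the graphs of maps in which at most $d$ countries meet at a point [4, 7]. The case $d=3$ gives the graphs of Euler genus at most $g$, and the case $g=0$, $d=\infty$ gives the classical map graphs.

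Two basic questions are well understood for $d=3$. Embeddability in a fixed surface can be tested in linear time [16]. Deleting $k$ vertices to reach a planar graph [12, 14], or a graph of bounded genus [13], is fixed-parameter tractable.

For map graphs, the published work concerns only recognition on the sphere. Thorup [20] announced a polynomial-time algorithm whose exponent is estimated at about 120. Faster algorithms handle $d=4$ [3, 5], outerplanar witnesses [15] and inputs of bounded treewidth [1]. Angelini et al. [1] suggest the extension to other surfaces as a research direction. For modification problems, the only method we know is to try all $n^{O(k)}$ choices.

The usual tools do not apply directly. Deleting one edge can destroy the property of being a map graph [4], so inserting an edge can restore it. Moreover, two witnesses of one graph need not have the same special vertices, even deep inside a grid.

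### Our results and methods

**Our results.** We consider the following problem.

> **Map Editing**
> **Input:** A graph $G$, values $g$ and $d$, and three budgets with sum $k$.
> **Question:** Can $G$ be turned into a $(g,d)$-map graph by vertex deletions, edge deletions and edge insertions, each within its own budget?

The problem is NP-hard even for $g=0$ and $d=\infty$. Indeed, a triangle-free graph is a map graph exactly when it is planar, so subdividing all edges gives a reduction from Planar Vertex Deletion.

**Theorem 1.1.** *Map Editing can be solved in time $f\cdot n^4$, where $f$ is a computable function of $g$, $k$ and, if it is finite, $d$. On a yes-instance the algorithm outputs the operations and a witness of the resulting graph.*

Our contribution concerns the cases $g>0$ or $k>0$, summarized in Table 1. The proof does not use Thorup's algorithm. The function $f$ is very large.

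| Problem ($d=\infty$) | Our result | Previous work |
|---|---|---|
| Recognition, Euler genus $g\ge1$ | $f(g)\,n^4$ | no polynomial algorithm |
| Vertex deletion, sphere | $f(k)\,n^4$ | $n^{O(k)}$, using [20] |
| Edge deletion, insertion or editing, sphere | $f(k)\,n^4$ | $n^{O(k)}$, using [20] |
| All operations, Euler genus $g\geq 1$ | $f(g,k)\,n^4$ | no polynomial algorithm |

*Table 1: Our results and the best previous bounds known to us.*

**Methods.** We start from two ideas of Fomin et al. [9], who assume that a planar witness is given and solve optimization problems on its map graph. First, either the witness has a large grid minor, or the map graph has a tree decomposition whose bags are unions of few cliques. Second, some solution crosses all these bags only a few times.

In our setting the solution is itself a witness. Section 3 proves that some witness of the edited graph has bounded crossing at every node of a decomposition derived from the *old* witness. This settles the case without a large grid.

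For large grids we follow the irrelevant vertex method [19], as used by Grohe [11] and by Marx and Schlotter [14], together with iterative compression [18]. The main new ingredient is the Gluing Lemma of Section 4. It joins the inside of one witness to the outside of another, although the two may disagree throughout the annulus where they overlap. Section 5 applies it to surfaces and edited graphs.

## 2 Preliminaries

**Witnesses.** We call a special vertex a *special* and identify it with its set of neighbors. It *covers* the edges between its members. Restricting a witness to a vertex subset gives a witness of the induced subgraph. After discarding repeated specials and those with fewer than two members, a witness has size $O(n+g)$ by Euler's formula. A solution of Map Editing *touches* the deleted vertices and the ends of the edited pairs, so it touches at most $2k$ vertices.

**Surfaces.** We use the following standard facts [16, 17].

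- Euler genus is additive over components.
- A graph of Euler genus at most $g$ has no $K_{3,2g+3}$ minor. The class of these graphs has a computable finite list of excluded minors, and an embedding can be found in linear time for fixed $g$.
- Let $K$ be a connected subgraph of a cellularly embedded graph. The embedding induced on $K$ has no larger Euler genus. If the genera are equal, every face of $K$ in the original surface is an open disk.

In a grid minor, the boundary of each rectangle lifts to a cycle through the corresponding branch sets. The minor is *flat* if each such cycle bounds a disk that contains the branch sets strictly inside the rectangle and avoids those strictly outside.

**Proposition 2.1** ([10, 19]). *Given $t$ and a graph $B$ embedded with Euler genus at most $g$, one can find in time $f(g,t)|B|^2$ either a flat $t\times t$ grid minor or a tree decomposition whose width is bounded by a computable function of $g$ and $t$.*

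**Proposition 2.2** ([2, 6]). *Given a labeled graph with a tree decomposition of bounded width and a fixed $\mathrm{MSO}_2$ formula, one can find a satisfying assignment, or report that none exists, in linear time.*

## 3 Editing on a Few Cliques Tree Decomposition

This section handles the case in which a known witness has small treewidth.

**Lemma 3.1.** *Suppose we are given an instance of Map Editing, a set $S\subseteq V(G)$, and a witness $B$ of $G-S$ of size $O(n+g)$ with a tree decomposition of width less than $w$. Then the instance can be solved, and a witness found, in time $f\cdot n^2$, where $f$ also depends on $w$ and $|S|$.*

Add $S$ to every bag. Make the tree $\mathcal T$ rooted and binary, and give each $v\in V(G)$ its own leaf, whose bag contains $v$. Let $V_t$ be the set of vertices whose leaves are at or below the node $t$.

As in [9], every edge leaving $V_t$ has an end in the bag of $t$ or lies in one of the at most $w$ cliques given by the specials of that bag. Hence, in any graph $G'$ obtained by at most $k$ operations, the vertices fall into a bounded number $c$ of *types* that determine all adjacencies across the cut. Each touched vertex and each vertex of the bag has its own type. The type of any other vertex lists its neighbors among these vertices and the specials of the bag that contain it.

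**Lemma 3.2 (Bounded Crossing Lemma).** *There is a computable $c'=c'(c,g)$ such that, if $G'$ is a $(g,d)$-map graph, then some $(g,d)$-witness of $G'$ has a tree decomposition on $\mathcal T$ of width less than $c'$ in which every vertex of $G'$ occurs at its own leaf.*

*Proof.* Choose the witness $B'$ to minimize first the total size of the specials with at least three members, and then the number of specials. An edge is *private* to a special if no other special covers it.

Every member of a special $\sigma$ is incident with a private edge of $\sigma$, since otherwise it could be dropped. If $|\sigma|\ge3$, then no member $p$ meets all private edges. Otherwise we could replace $\sigma$ by the pairs $\{p,u\}$, which amounts to contracting $\sigma$ into $p$ and subdividing. So in this case the private edges include two disjoint edges or a triangle.

*Claim.* For every $t$, the number of disjoint paths of $B'$ from $V_t$ to $V(G')\setminus V_t$ is bounded in terms of $c$ and $g$.

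Suppose there are very many. Each contains a subpath $a_i\sigma_ib_i$ with $a_i\in V_t$ and $b_i\notin V_t$. Extend $(a_i,b_i)$ to an 8-tuple of members of $\sigma_i$, allowing repetitions. Include the other end of a private edge at $a_i$ and of one at $b_i$. If $|\sigma_i|\geq3$, also include the vertices of two disjoint private edges or of a private triangle.

By the sunflower lemma and pigeonhole, we may pass to a large subfamily in which every coordinate has a fixed side and type, and is of one of two kinds. Either it is a *pole*, the same vertex in all tuples, or its value in each tuple occurs in no other tuple. The coordinates $a_i$ and $b_i$ are not poles.

Call two non-pole coordinates $u_i\in V_t$ and $v_i\notin V_t$ a *crossing pair*. By the types, $u_iv_j$ is an edge for all $i,j$. Color each pair $i<j$ by a special covering $u_iv_j$, and apply the canonical Ramsey theorem [8].

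- If the coloring is injective, or depends injectively on $i$ alone, then three of the $u_i$ together with their specials are the hubs of a $K_{3,2g+3}$ minor.
- If it depends injectively on $j$ alone, three of the $v_j$ are such hubs.

So the coloring is constant on a large subfamily. After repeating this for all crossing pairs, each of them lies, for all remaining $i$, in a fixed special different from every remaining $\sigma_i$.

Call these fixed specials and the poles *hubs*. Every hub is adjacent to each of the disjoint connected sets formed by $\sigma_i$ and its non-pole coordinates. So there are at most two hubs, and at least one is a special.

If there is a pole, the one special hub contains all non-pole coordinates. Some chosen private edge avoids the pole and is then covered twice, a contradiction.

Otherwise the hubs are specials $\tau,\tau'$, possibly equal, and every coordinate lies in $\tau\cup\tau'$. The chosen private edge at $a_i$ is not a crossing pair, so its ends lie in $V_t$, one in $\tau\setminus\tau'$ and one in $\tau'\setminus\tau$. Both form crossing pairs with $b_i$, so $b_i\in\tau\cap\tau'$. Then the chosen private edge at $b_i$ is covered twice. This proves the claim.

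It remains to choose the separators consistently, which is a standard uncrossing. Put a loop at every vertex of $G'$ in $B'$. For an edge set $F$, let $\lambda(F)$ count the vertices incident both with $F$ and with its complement. This function is symmetric and submodular.

Among the edge sets whose loops are exactly those at $V_t$, choose $F_t$ to minimize first $\lambda$ and then size. By the claim and Menger's theorem, $\lambda(F_t)\le\kappa$ for a bounded $\kappa$. Submodularity gives $F_t\subseteq F_{t'}$ when $t$ is below $t'$. The inequality $\lambda(F)+\lambda(F')\ge\lambda(F\setminus F')+\lambda(F'\setminus F)$ gives $F_t\cap F_{t'}=\emptyset$ for incomparable nodes.

Assign each edge to the lowest node $t$ with the edge in $F_t$. Place each vertex of $B'$ on the subtree spanned by the nodes of its edges. This is a tree decomposition. A bag has at most $3\kappa$ vertices that also occur in a neighboring bag, and at most one other vertex of $G'$. Its remaining specials are distinct subsets of these vertices, so its size is bounded. ∎

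*Proof of Lemma 3.1.* Take the strong product $\mathcal T\boxtimes K_{c'}$ and identify each $v\in V(G)$ with one vertex over its leaf. Add $B$ and the edges of $G$ at $S$, with labels distinguishing these parts. The resulting graph has a tree decomposition of bounded width on $\mathcal T$, and adjacency in $G$ is first-order definable in it.

By Lemma 3.2, if a solution exists, then some witness of the edited graph is a minor of $\mathcal T\boxtimes K_{c'}$ in which each vertex lies in its own branch set. An $\mathrm{MSO}_2$ formula can guess the operations, the branch sets (as components of a subgraph), and the edges joining them. It can then check that this minor is a witness of the edited graph, obeys the bound $d$, and has none of the excluded minors for Euler genus $g$. Apply Proposition 2.2. ∎

## 4 Gluing Two Witnesses

We now prove the main technical lemma.

**Lemma 4.1 (Gluing Lemma).** *For $h\in\{1,2\}$, let $H_h$ be a connected graph with a plane witness $B_h$ of size $O(n)$. Let $V(H_h)=I_h\uplus A\uplus O_h$, where $I_h$ and $O_h$ are connected and nonadjacent. Suppose that $A$ has the same edges to itself, to $I_h$ and to $O_h$ in both graphs, and that:*

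1. *$I_2$ and $O_2$ are at distance at least 20 in $H_2$;*
2. *$H_2$ has two $I_2$–$O_2$ paths $P_1,P_2$ at distance at least 10;*
3. *some cycle of $B_2$ separates $I_2$ from $O_2$ and avoids $N_{H_2}[I_2\cup O_2]$.*

*Then a plane witness of $H_2[I_2\cup A]\cup H_1[A\cup O_1]$ can be computed in time $O(n^2)$. Each of its specials is contained in a special of $B_1$ or $B_2$. The specials meeting $O_1$ are those of $B_1$, drawn as in $B_1$.*

We allow parallel edges at specials contained in $O_1$, since these specials are never modified. The plan is to choose a cycle in $A$ and find on it a set of *ports* that both witnesses can expose in the same cyclic order. We omit the index $h$ when it does not matter.

### 4.1 Choosing the cycle

A vertex of $A$ is *free* if it has no neighbor in $I\cup O$. Let $Z=z_1z_2\dots$ be an induced cycle of free vertices, indexed cyclically. Its vertices are *junctions*, and $\{z_i,z_{i+1}\}$ is *step $i$*. A vertex outside $Z$ *ties* $z_j$ if it is adjacent to $z_{j-1}$, $z_j$ and $z_{j+1}$.

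A *frame* is a cycle $z_1s_1z_2s_2\dots$ of a witness. Its *inner* side is the one containing $I$, and the other side is *outer*. An edge whose ends lie on different sides is covered by a frame special.

**Lemma 4.2.** *We can choose $Z$ with the following properties.*

- **(Z1)** *The junctions adjacent to a free vertex outside $Z$ lie among three consecutive ones. Those adjacent to either of two adjacent such vertices lie among four consecutive ones.*
- **(Z2)** *In $B_2$, frames separate $I_2$ from $O_2$, and all vertices tying a given junction lie on the same side.*
- **(Z3)** *Every vertex is nonadjacent to at least two junctions.*

*Proof.* Work in $H_2$ and $B_2$. Call a closed walk on free vertices and specials *odd* if it crosses a fixed arc from $I$ to $O$ an odd number of times. An odd walk contains a separating cycle. That cycle passes within distance 1 of both $P_1$ and $P_2$, so it has at least 16 vertices of $H_2$. In particular, the parity of a closed walk of $H_2$ on free vertices does not depend on the specials used.

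Odd walks exist by condition 3. A shortest one is an induced cycle, and no path of free vertices shortcuts it. This gives (Z1). It has two junctions at distance at least 8, which together with their successors give (Z3).

If a free vertex $v\notin Z$ is adjacent to $z_{j-1}$ and $z_{j+1}$, then replacing $z_j$ by $v$ gives another shortest odd cycle. We call this a *push* at position $j$, inward or outward according to the side of $v$. The frame moves to that side, so a sequence of pushes in one direction has length $O(n)$.

*An outward push creates no inner tie at another position.* The specials bounding the region swept by the push contain no junction except $z_{j-1},z_j,z_{j+1}$ and $v$. So a vertex adjacent to any other junction keeps its side. Now let $u$ be an inner tie of $z_{j+1}$ after the push. It is adjacent to $z_{j+2}$, so it was inner before. Hence $uv$ was covered by $s_{j-1}$ or $s_j$. Then $u$ is adjacent to $z_j$ and already tied $z_{j+1}$. Position $j-1$ is symmetric. Likewise, an inward push creates no outer tie at another position.

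We now push in three stages.

*Stage 1.* Push inward as long as possible. All remaining inner ties lie in $N(I)$. Let $J$ be the set of positions with an inner tie. The junctions at and next to these positions are within distance 2 of $I$. Let $J'$ be a maximal subset of $J$ without consecutive positions.

*Stage 2.* Push outward at positions of $J$ as long as possible, keeping the junctions at $J'$ within distance 6 of $I$. All outer ties at $J$ stay within distance 8 of $I$, so they are free. Afterwards, positions outside $J$ have no inner tie and positions in $J\setminus J'$ have no outer tie.

*Stage 3.* Suppose a position $j\in J'$ still has an outer tie. That tie is at distance at least 7 from $I$. So both neighboring junctions are at distance at least 6, and their positions lie in $J\setminus J'$. All their common neighbors are free. Push inward at $j$ until it has no inner tie.

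Now every position lacks ties on one side, which is (Z2). ∎

### 4.2 Blocks and fans

The *channel* $\mathrm{Ch}_i$ is the set of common neighbors of $z_i$ and $z_{i+1}$. An edge is *loose* if both ends lie in one channel. The *blocks* are the components of $H_h-Z$ after deleting all loose edges. Each block lies on one side of any frame.

Let $M$ be the block containing $N[I]$ and $C$ the block containing $N[O]$. They are distinct by (Z2). Apart from the sets $I_h$ and $O_h$, the blocks are the same in both graphs.

Following $P_1$ and $P_2$ up to their first vertices with a junction neighbor shows that $M$ is adjacent to two junctions at distance at least 8. The same holds for $C$. Hence:

- **(B1)** No vertex is adjacent to all junction neighbors of $M$, or to all those of $C$.

If $u,v\in \mathrm{Ch}_i$ lie in different blocks, one of them is free. So (Z1) gives:

- **(B2)** The common junction neighbors of such $u$ and $v$ form a subpath of $Z$ with two or three vertices.

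A block is a *piece* if its junction neighbors lie within one step, and is *large* otherwise. A *piece of step $i$* is a piece meeting $\mathrm{Ch}_i$. Only pieces can lie between two specials covering the same step. So the side of a large block does not depend on the frame.

Fix a frame. A *run* of $v\notin Z$ is a maximal subpath $z_a\dots z_b$ of $Z$ inside $N(v)$ with at least one step. Choose *spokes*, that is, specials $\sigma\supseteq\{v,z_a\}$ and $\tau\supseteq\{v,z_b\}$. We take $\sigma=s_a$ if $v\in s_a$, and $\tau=s_{b-1}$ if $v\in s_{b-1}$.

The *fan* of this run is the open region, on the side of $v$, between the walk $z_a\sigma v\tau z_b$ and the part of the frame along the run. If $\sigma=s_a$, then $z_a$ is not on its boundary. If $\sigma=\tau=s_a$, it is empty. Directly from the definition:

- **(B3)** If step $i$ is in the run and $s_i$ is not a spoke, the fan contains all members of $s_i\setminus(Z\cup\{v\})$ on the side of $v$.

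**Lemma 4.3.** *Let $\Delta$ be a fan of $v$ with run $z_a\dots z_b$, and let $K$ be a block not containing $v$.*

**(a)** *If $K$ meets $\Delta$, then $K\subseteq\Delta$, and the junction neighbors of $K$ lie in the run.*

**(b)** *Let $K\subseteq\Delta$ be large, and let a special $\rho$ contain $v$ and a step $i$ of the run. Then $K\cap \mathrm{Ch}_i\subseteq\rho$. If $i=a$, then $\rho$ contains all neighbors of $z_a$ in $K$, and symmetrically if $i=b-1$.*

**(c)** *Let $u\in K$ be on the side of $v$, and let a run of $u$ share step $i$ with this run. If neither vertex lies in the corresponding fan of the other, then the runs share only step $i$, and some special contains $u,v,z_i,z_{i+1}$.*

*Proof.* (a) A member of $K$ in the spoke $\sigma$ is joined to $v$ by a loose edge and is adjacent to $z_a$. By (B2) and the maximality of the run, it lies in $\mathrm{Ch}_a$. So all edges of $K$ covered by $\sigma$ are loose. The same holds for $\tau$ and for the frame specials, so $K$ cannot leave $\Delta$. The specials in the closure of $\Delta$ contain no junction outside the run.

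(b) The run has at least two steps, so $\rho$ contains an interior junction of the run and lies in the closure of $\Delta$. The edges from $\rho$ to $v,z_i,z_{i+1}$ cut $\Delta$ into a left part, a right part and a part between $\rho$ and $s_i$. Some of these may be empty.

The block $K$ lies in a single part. Since it is large, that is the right part with $i<b-1$, or the left part with $i>a$. In the first case, $z_i$ is not on the boundary of the part, and $\rho$ is the only boundary special containing $z_i$. So all neighbors of $z_i$ in $K$ lie in $\rho$. The second case is symmetric, with $z_{i+1}$.

(c) Suppose first that the runs differ. By symmetry, an end $z_c$ of the run of $u$ is interior to the run of $v$. Since $u\notin\Delta$, a special covering $uz_c$ must be a spoke of $v$. It therefore contains an end of the run of $v$, consecutive with $z_c$. The runs share exactly this step, and the spoke is the required special.

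Now suppose the runs are equal, and that no special contains $u$, $v$ and both ends of the run. By (B3), a frame special is a spoke of one vertex exactly when it is a spoke of the other. The walk through the spokes of $u$ avoids $\Delta$, so it encloses $v$, a contradiction. Hence such a special exists, and the run is a single step. ∎

### 4.3 Red and blue blocks

Color $M$ *red*. Repeatedly color red every large block that lies in a fan of a red vertex, for some frame and spokes in $B_1$ or $B_2$. Color the remaining large blocks *blue*. Let $X_i$ and $Y_i$ be the sets of red and blue vertices of $\mathrm{Ch}_i$.

**Lemma 4.4.**

**(a)** *The junction neighbors of any red block other than $M$ lie in a run of a vertex of $M$. Hence $C$ is blue, and $X_i\ne\emptyset$ implies $M\cap \mathrm{Ch}_i\neq\emptyset$.*

**(b)** *If a red vertex ties $z_j$, then a vertex of $M$ ties $z_j$, and no blue vertex does.*

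**(c)** *No red block lies in a fan of a blue vertex.*

**(d)** *Vertices $x\in X_i$ and $y\in Y_i$ have exactly two common junction neighbors. If they are adjacent, or lie on the same side in a witness, then some special of that witness contains $x,y,z_i,z_{i+1}$.*

*Proof.* Part (a) follows from Lemma 4.3(a) by induction, together with (B1).

For (b), part (a) gives $w\in M$ tying $z_j$. Let $v\notin M$ also tie $z_j$. By (Z2), $v$ is inner in $B_2$. By Lemma 4.3(c), one of $v,w$ lies in a fan of the other. By (B1) it is $v$, so $v$ is red.

For (c), the block $M$ is excluded by (B1). Any other such block has two nonconsecutive junction neighbors, which lie both in a run of some $w\in M$ and in a run of the blue vertex. One of these two vertices is free. By (Z1) and (Z3) they tie a common junction, contrary to (b).

The first statement of (d) follows from (B2) and (b). If $x,y$ are on the same side, use (c) and Lemma 4.3(c). If they are adjacent and on different sides, use $s_i$. ∎

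Step $i$ is *rigid* if an edge joins $X_i$ to $Y_i$. It is *soft* if both sets are nonempty and no edge joins them. All other steps are *plain*. At a soft step, Lemma 4.4(a) and (d) show that $X_i$ is inner and $Y_i$ is outer in both witnesses.

A *link* at step $i$ is a path from $X_i$ to $Y_i$ whose internal vertices lie in pieces of step $i$. By Lemma 4.4(d) and the definition of a piece, a link can cross a frame only through $s_i$.

**Lemma 4.5.** *For every rigid step $i$ there is a set $T_i\supseteq\{z_i,z_{i+1}\}$ that is a special of both witnesses. With $s_i=T_i$, both witnesses have the following properties.*

**(a)** *Every link at step $i$ has an edge inside $T_i$.*

**(b)** *If $Y_i$ has an inner vertex, then $T_i$ contains all inner vertices of $\mathrm{Ch}_i$.*

*Proof.* Fix a witness. If $X_i$ is inner and $Y_i$ is outer, any special covering the step works. Otherwise some side is *mixed*, meaning that it contains some $x\in X_i$ and some $y\in Y_i$. Take the inner side if it is mixed. By Lemma 4.4(d), a special $T$ contains $x,y,z_i,z_{i+1}$. Put $T$ in the frame.

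Every $v\in \mathrm{Ch}_i$ on this side belongs to $T$. Otherwise its fan contains $x$ and $y$, by (B3). Then $v$ is not in a piece, since $x$ lies in a large block. It is not red, since $y$ is blue. It is not blue, by Lemma 4.4(c).

This proves (b). It also proves (a) if the other side is not mixed, since a link without an edge in $T$ stays on one side.

Suppose both sides are mixed, and let $u\in Y_i$ be inner. We have just shown that $u$ is adjacent to all of $M\cap \mathrm{Ch}_i$. By induction on the coloring, $u$ is adjacent to all of $X_i$. Indeed, let $x\in X_i$ be colored red because of a fan of $x'\in X_i$ in $B_h$. By induction and Lemma 4.4(d), a special of $B_h$ contains $x',u,z_i,z_{i+1}$. By Lemma 4.3(b), it contains $x$.

In particular, $u$ has an outer neighbor in $X_i$. The special covering that edge lies on every frame, so only one special covers step $i$. The previous argument now applies to both sides with the same $T$, and (a) follows.

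Finally, let $T$ and $T'$ be the specials obtained in the two witnesses, and let $xy$ be an edge from $X_i$ to $Y_i$. Both contain $x$ and $y$. For any other $v\in T\setminus Z$, one of $xvy$, $xv$ and $vy$ is a link, according to whether $v$ is in a piece, blue or red. So $v\in T'$ by (a). By symmetry, $T=T'$. ∎

From now on all frames use $T_i$ at rigid steps. For other steps, put $T_i=\emptyset$.

### 4.4 Ports

A junction $z_j$ is a *port* if a vertex of $M$ ties it, or if it has a neighbor in $M\setminus(T_{j-1}\cup T_j)$. The frame specials of rigid and soft steps are also *ports*. By Lemma 4.4(a), both junctions of a non-rigid step with $X_i\ne\emptyset$ are ports.

Delete $Z$, the pieces of soft steps, and all edges inside the sets $T_i$. Call the remaining components *cells*. By Lemma 4.5(a), no cell contains both colors. So each cell is *red*, *blue*, or *neutral*, where a neutral cell consists only of pieces. A cell is *anchored* if all its edges to non-port junctions lie inside sets $T_i$.

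**Lemma 4.6.** *Every red cell is anchored.*

*Proof.* Let $z_j$ be a non-port. We show by induction on the coloring that all its red neighbors lie in $T_{j-1}\cup T_j$. For $M$ this is the definition.

Let a large block adjacent to $z_j$ lie in a fan of a red vertex $x$. By Lemma 4.4(b), $x$ does not tie $z_j$, so $z_j$ is an end of the run, say the first. By induction $x\in T_j$, and Lemma 4.3(b) completes the step.

Now suppose a red cell contains a piece adjacent to $z_j$, say a piece of step $j$. Then $X_j\neq\emptyset$. No red vertex ties $z_j$, so $X_j\subseteq T_j$ by the above. The cell has an edge from some $x\in X_j$ to a piece vertex $e\notin T_j$. These two vertices are on the same side, so $x$ lies in the fan of $e$ by (B3). This is impossible for a vertex of a large block. ∎

Let $X^0$ be the union of the red cells and the anchored neutral cells.

**Lemma 4.7.** *Fix a frame in $B_h$. Let $X$ consist of $X^0$ and some pieces of soft steps, including all inner ones. Assume that, for each soft step $i$, every edge within $\mathrm{Ch}_i$ with exactly one end in $X$ is covered by $s_i$. After removing redundant incidences and redundant specials outside the frame, the following hold.*

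**(a)** *No component of $B_h$ minus the ports meets both $X$ and $V(H_h)\setminus X$.*

**(b)** *Delete $X$ and the non-frame specials that meet it. Then one inner face $\varphi$ is incident with all ports. Its boundary contains the path $z_is_iz_{i+1}$ for each soft step $i$.*

*Proof.* Put $\bar X=V(H_h)\setminus(X\cup Z)$. Every edge between $X$ and $\bar X$ is covered by the frame special of a rigid or soft step. Its ends have exactly two common junction neighbors, either by Lemma 4.4(d) or because one end is in a piece.

Let a non-frame special $\sigma$ meet both $X$ and $\bar X$. By the preceding paragraph, the frame covers all edges from $\sigma\cap Z$ to the rest of $\sigma$. We claim that it also covers all pairs in $\sigma\cap X$, or all pairs in $\sigma\cap\bar X$.

Otherwise take uncovered pairs $x,x'\in \sigma\cap X$ and $y,y'\in\sigma\cap\bar X$. The four edges between the pairs lie in four different frame specials. So each pair is adjacent to at least five junctions. One of the pairs consists of free vertices, contradicting (Z1).

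We may therefore remove $\sigma\cap X$ or $\sigma\cap\bar X$ from $\sigma$. By Lemma 4.6 and the definition of $X$, we may also remove all non-port junctions from non-frame specials meeting $X$. Finally, delete the non-frame specials that contain only junctions.

(a) It remains to check the frame special of a plain step $i$ that meets $X$. It avoids $\bar X$ by the first paragraph. Its junctions are ports, because either $X_i\neq\emptyset$ or it meets an anchored neutral cell.

(b) After the deletion, the place of $M$ lies in a single inner face $\varphi$. We first show that a fan $\Delta$ of a vertex $w\in M$ contains no vertex of $\bar X$. Large blocks in $\Delta$ are red, and pieces of soft steps in $\Delta$ are inner. Consider any other piece in $\Delta$.

*Its cell is not blue.* Otherwise it is a piece of a rigid step $i$, joined to $Y_i$ by a path without edges in $T_i$. That path is inner. By Lemma 4.5(b), its last edge lies in $T_i$, a contradiction.

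*If its cell is neutral, the cell is anchored.* Suppose the cell is adjacent to a non-port junction. That junction is an end of the run, say $z_a$, and $w\in T_a$. So $T_a$ is a spoke. As $\Delta\neq\emptyset$, the run has at least two steps. The other specials bounding $\Delta$ contain junctions outside step $a$, so the cell cannot leave $\Delta$. Hence all its edges to $z_a$ are covered by $T_a$.

Thus all these fans become part of $\varphi$. So $\varphi$ is incident with every junction tied by $M$, and with every $s_i$ such that $X_i\neq\emptyset$. If such a step is not rigid, all inner members of $s_i$ were in $X$, so the whole path $z_is_iz_{i+1}$ bounds $\varphi$. Any remaining port is joined to $M$ by a deleted special, and is incident with $\varphi$ too. ∎

### 4.5 Proof of the Gluing Lemma

*Preparing $B_2$.* Choose a frame, with specials $t_i$. For a soft step $i$, let $Q_i$ be the union of its pieces that are joined to $Y_i$ through pieces of step $i$ by paths with no edge inside $t_i$. These pieces are outer.

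We arrange that some $w_i\in \mathrm{Ch}_i\setminus(Q_i\cup Y_i)$ satisfies
$$N(w_i)\cap(Q_i\cup Y_i)=t_i\cap(Q_i\cup Y_i).$$
Any member of $t_i$ outside $Q_i\cup Y_i\cup Z$ works. If there is none, draw a new special $\{z_i,z_{i+1}\}$ alongside $t_i$ on the inner side and use it as $t_i$. This only shrinks the inner fans. Recompute $Q_i$ and take $w_i\in M\cap \mathrm{Ch}_i$.

Apply Lemma 4.7, with $X$ consisting of $X^0$ and the pieces of soft steps outside the sets $Q_i$. Let $Y$ be the component of $B_2$ minus the ports that contains $C$. Let $P$ be the set of ports adjacent to $Y$. By part (a), $Y$ avoids $X$.

By part (b), we can draw a star in $\varphi$ that is disjoint from $Y$ and reaches $P$ in frame order. Contracting $Y$ and keeping one edge to each port gives a second star. The two stars form a plane $K_{2,|P|}$, so they have the same cyclic order. Hence $B_2-Y$ has a face on which $P$ appears in frame order.

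*Preparing $B_1$.* Choose a frame, with specials $s_i$. Apply Lemma 4.7 with $X^0$ and the inner pieces of soft steps, and perform the deletion of part (b). Rigid steps already agree with $B_2$. We repair each soft step $i$ as follows.

Consider the part of $B_1$, before the deletion, formed by the path $z_is_iz_{i+1}$, the inner vertices of $Q_i$, the vertex $w_i$ if it is inner, and the inner specials restricted to these vertices. If $w_iz_i$ was covered only by $s_{i-1}$, draw a special $\{w_i,z_i\}$ alongside it. Do the same for $z_{i+1}$. This part lies on one side of the path, so we can draw a copy of it in $\varphi$ along that path. Different steps use different copies of $w_i$.

Delete the vertices of pieces of step $i$ outside $Q_i\cup\{w_i\}$. Contract $w_i$ and its specials into a single special $t_i'$. By the choice of $w_i$,
$$t_i'=\{z_i,z_{i+1}\}\cup\bigl(t_i\cap(Q_i\cup Y_i)\bigr).$$

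Put $t_i'$ in the frame. The blocks of $Y_i$ are large, so they stay outer. The pieces in $Q_i$ are joined to $Y_i$ without edges inside $t_i'$, so they are outer too. All other pieces attached only to this step have been deleted. After discarding inner specials that contain only junctions, $t_i'$ is therefore incident with the face of the other ports.

*Gluing.* Let $Y^*$ be the set of vertices of $H_2$ in $Y$, with $O_2$ replaced by $O_1$. Restrict the repaired $B_1$ to $Y^*$ and the junctions in $P$, keeping all non-port specials and the port specials that correspond to $P$. This graph has a face with $P$ in frame order. Draw $B_2-Y$ in that face, mirrored if necessary, and identify corresponding ports.

Every special of the result is a clique of the target graph and is contained in a special of $B_1$ or $B_2$. A merged port has exactly the members of $t_i$. All edges are covered:

- An edge from $Y^*$ to $Y^*$ or to a junction in $P$ is covered by the part from $B_1$.
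- Any other edge at $Y^*$ lies in a merged port.
- An edge with no end in $Y^*$ is covered by $B_2-Y$, unless it is a plain step with both junctions in $P$. In that case $s_i$ covers it.

No special meeting $O_1$ was changed.

*Running time.* A special contains at most two junctions, so there are $O(n)$ runs in total. We find $Z$ by $O(n)$ breadth-first searches that track parity, followed by $O(n)$ pushes. Two choices of frame and spokes give fans that differ by regions containing only pieces, by the argument of Lemma 4.3(a). So one linear-time search per run and witness determines the red blocks. Everything else takes a linear-time search per step or a constant number of passes over the pairs of vertices. The total is $O(n^2)$. ∎

## 5 Map Editing

We prove Theorem 1.1 by solving its compression version.

**Lemma 5.1.** *Given an instance of Map Editing, a set $S$ with $|S|\le2k+1$, and an embedded $(g,d)$-witness $B$ of $G-S$ of size $O(n+g)$, one can solve the instance and find a witness in time $f\cdot n^3$.*

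Put
$$\ell=200(g+1),\qquad R=(2k+1)(\ell+1)+4,\qquad m=(2k+1)(2g+2k+3)+1.$$
Suppose that $B$ has a sufficiently large flat grid minor. In it, choose a horizontal sequence of $m$ square subgrids of radius $R$, called *windows*. Choose $2k+1$ row segments above them and $2k+1$ below them, called *rails*, each spanning all windows. Keep the windows 30 rows or columns away from each other and from the rails, and keep everything that far from the border. Parts of the grid this far apart are separated by many disjoint cycles, so they are nonadjacent in $G$.

Let $W$ be the component of $G-S$ containing the vertices of the grid. In a window, let $D_1,\dots,D_R$ be the concentric cycles. Let $U_r$ be the set of vertices of $W$ on or inside $D_r$, and let $L(a,b)$ be the set of those on or between $D_a$ and $D_b$.

These sets are connected. Indeed, an edge crossing $D_r$ is covered by a special on $D_r$, so its ends have neighbors on $D_r$. Also, the neighbors of $U_r$ in $G-S$ lie in $U_{r+2}$. We say that $v\in S$ *sees* the window if it has a neighbor in $U_R$.

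**Lemma 5.2.** *If $v\in S$ sees at least $2g+2k+3$ windows, then every solution deletes $v$.*

*Proof.* Suppose a solution keeps $v$. Some upper rail and some lower rail are untouched. Let $F^+$ and $F^-$ be the sets of vertices of $G$ in their branch sets. Among the windows seen by $v$, at least $2g+3$ have both $U_R$ and the central column untouched.

For each such window $j$, let $K_j$ consist of $U_R$ and two paths along the column. The paths go up and down, and stop at their first vertices with a neighbor in $F^+$ and $F^-$, respectively. The sets $K_j$ are connected and pairwise nonadjacent. Each has exactly one vertex adjacent to $F^+$ and exactly one adjacent to $F^-$.

In a witness of the edited graph, take the following branch sets: $\{v\}$; each of $F^+$ and $F^-$ with all specials meeting it; and each $K_j$ with all remaining specials meeting it. They are disjoint. They are connected, because a special covering an edge of $K_j$ cannot meet $F^+\cup F^-$. For the same reason, a special covering an edge from $v$ to $U_R$ belongs to the branch set of $K_j$. This gives a $K_{3,2g+3}$ minor, a contradiction. ∎

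**Lemma 5.3.** *Suppose no vertex of $S$ sees a window, and let $z$ be a vertex of $G$ on its cycle $D_1$. From a solution and witness for $G-z$, one can compute a solution and witness for $G$ in time $f\cdot n^2$.*

*Proof.* Among the $2k+1$ disjoint sets $L(a,a+\ell)$ with $a=2+j(\ell+1)$ and $0\le j\le2k$, choose an untouched one. Discard all operations involving a vertex of $W$ strictly inside $D_a$. We show that the remaining operations solve $G$.

Let $G_1$ be the edited graph with the vertices of $W$ strictly inside $D_a$ removed. It is an induced subgraph of the graph for which we have a witness. Consider its component containing $L(a,a+\ell)$, and embed the witness of that component cellularly with minimum Euler genus. The other components stay unchanged.

For $a\le r\le a+\ell$, let $\Gamma_r$ be the restriction of this witness to the vertices of the component other than those of $W$ strictly inside $D_r$. Keep all specials that meet these vertices. The graphs $\Gamma_r$ are connected and nested. Their induced embeddings have Euler genus at most $g$, so for some $r\in\{a,a+200,\dots,a+200g\}$ the graphs $\Gamma_r$ and $\Gamma_{r+200}$ have the same genus.

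In the cellular embedding of $\Gamma_r$, the connected set $L(r,r+190)$ therefore lies in a face of $\Gamma_{r+200}$ that is an open disk. Collapse the complement of that disk to a point $o$. All edges entering the disk come from specials, so we may regard $o$ as a special. This gives a plane witness $B_1$ of a connected graph $H_1$. All members of $o$ lie outside $D_{r+190}$.

We apply the Gluing Lemma with the following sets.

- $A$ is the set of vertices of $W$ strictly between $D_{r+30}$ and $D_{r+150}$.
- $I_1=L(r,r+30)$ and $O_1=V(H_1)\setminus(I_1\cup A)$.
- $H_2=G[U_{r+160}]$, with $I_2=U_{r+30}$ and $O_2=L(r+150,r+160)$. Its plane witness $B_2$ is the restriction of $B$.

The set $O_1$ is connected, because $H_1$ is connected and every vertex of $O_1$ with a neighbor in $A$ lies on $D_{r+150}$ or has a neighbor on it. Since $A$ is untouched and has no neighbor in $S$, its edges are the same in both graphs.

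Condition 1 follows from the concentric cycles, and $D_{r+90}$ gives condition 3. For condition 2, take paths along the two halves of the central row. They are separated in $B$ by 20 disjoint cycles. After extending each end by at most one edge to reach a vertex of $G$, they are at distance at least 10 in $H_2$.

In the resulting plane witness, $o$ is drawn as before. Undo the collapse. We obtain a witness, on the surface of $\Gamma_r$, in which the whole inside of the window has its original edges from $G$. Every special is a pair or is contained in a special of one of the two given witnesses, so the bound $d$ holds. Additivity of Euler genus over components completes the proof. ∎

*Proof of Lemma 5.1.* Apply Proposition 2.1 to $B$. If it returns a tree decomposition, use Lemma 3.1.

Otherwise, suppose some $v\in S$ sees at least $2g+2k+3$ windows. By Lemma 5.2 we delete $v$ and decrease the budget for vertex deletions, rejecting if that budget is already zero. If there is no such $v$, the choice of $m$ leaves a window seen by no vertex of $S$. We then delete a vertex $z$ as in Lemma 5.3. This is safe because induced subgraphs of yes-instances are yes-instances, and Lemma 5.3 gives the converse.

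Restrict $B$ and repeat. There are at most $n$ rounds. When a solution is found, restore the deleted vertices in reverse order, using Lemma 5.3 for each $z$ and adding each $v$ to the solution. Each round and each restoration takes time $f\cdot n^2$. ∎

*Proof of Theorem 1.1.* Add the vertices of $G$ one at a time, maintaining a solution and an embedded witness of size $O(n+g)$ for the current induced subgraph. When a vertex $x$ arrives, let $S$ consist of $x$ and the touched vertices. Restricting the current witness gives a witness of the enlarged graph minus $S$, so Lemma 5.1 applies. If it rejects, then $G$ is a no-instance. There are $n$ such steps. ∎

## 6 Conclusion

We showed that editing a graph into a map graph is fixed-parameter tractable, with the Euler genus and the number of operations as parameters. Several questions remain.

- Can the dependence on $g$ and $k$ be made comparable to that for ordinary embeddings [12, 13]?
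- Does the theorem extend to maps that must cover the whole surface? That class is not closed under vertex deletion, which our algorithm uses.
- Can the dependence on a finite $d$ be made polynomial? Only Lemma 3.1 stands in the way.
- Lemma 4.5 identifies cliques on which two witnesses must agree. Can this lead to a polynomial-time isomorphism test for map graphs?
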